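\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theo}{Theorem}
\newtheorem{defi}[theo]{Definition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newenvironment{rk}{\begin{quote}{\bf Remark} --}{\end{quote}}
\newenvironment{pf}{\medbreak\noindent{\bf Proof~---}}{\hfill$\square$\medbreak}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\FF}{\mathbb F}
\newcommand{\GG}{\mathbf G}
\newcommand{\HH}{\mathbf H}
\newcommand{\Gr}{\mathcal G}
\newcommand{\YY}{\mathcal Y}
\newcommand{\rank}{\operatorname{rk}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\End}{\operatorname{End}}

\title{\bfseries A Polynomial Lower Bound for the Rank of Cocompact Congruence Subgroups in Real Rank One}
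\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, in a cocompact arithmetic lattice of real rank one, every congruence subgroup of index $v$ needs at least $cv^\alpha$ generators, where $c,\alpha>0$ depend only on the lattice. The proof rests on a splitting criterion for groups acting on Gromov hyperbolic spaces. The same criterion proves the logarithmic freeness bound conjectured by Gromov: a $k$-generated group acting on a $\delta$-hyperbolic space with all displacements greater than $(30\log_2k+200)\delta$ is free.
\end{abstract}

\tableofcontents

\section*{Introduction}

The {\em rank} $\rank(\Gamma)$ of a group is the least size of a generating set. For lattices in a simple Lie group, Gelander~\cite{Gel} proved that it is at most linear in the covolume. Lower bounds are much harder to find, and often there are none. In higher real rank, non-uniform lattices are generated by logarithmically many elements (Lubotzky and Slutsky~\cite{LS}). In real rank one, every closed hyperbolic $3$-manifold has covers of bounded rank and arbitrarily large degree, by virtual fibering (Agol~\cite{Agol}). The natural question therefore concerns {\em congruence} subgroups in real rank one: does their rank grow like a power of their index?

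Two kinds of partial answers are available. The first one is homological. In some towers of real hyperbolic manifolds the first Betti number grows like a power of the volume (Xue~\cite{Xue}). This says nothing for lattices in $\mathrm{Sp}(n,1)$, $n\geq2$, whose finite index subgroups all have finite abelianization. The second one is geometric. Gromov stated in~\cite[5.3.A]{Gro87} that a $k$-generated group acting on a $\delta$-hyperbolic space is free as soon as all displacements exceed a constant times $\delta\log k$. He later pointed out that the available argument requires displacements of order $\delta k\log k$, and left the logarithmic bound as a conjecture~\cite[\S2.4]{Gro09}. Other proofs of freeness for large displacements are due to Kapovich and Weidmann~\cite{KW03}, Arzhantseva~\cite{Arz}, and Avramidi and Delzant~\cite{AD}. The logarithmic bound was obtained by Belolipetsky and D\'oria~\cite{BD} for hyperbolic $3$-manifolds, by methods specific to dimension three. Even in full generality, this conjecture would not answer the question, since a congruence subgroup of huge index may contain short elements, and even a fixed lattice of a smaller Lie group.

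\medskip

Section~\ref{Background} fixes the notations and states the results we quote.

\medbreak

Section~\ref{Criteria} is geometric. Theorem~\ref{Splitting} says that a one-ended group with few generators preserves a connected set which is very sparse outside the thin part of the action. We use carrier graphs of almost minimal length, as White~\cite{White} and Souto~\cite{Souto} do for $3$-manifolds, and we merge their short parts step by step, following the scheme of Kapovich and Weidmann~\cite{KW04}. The new point is Lemma~\ref{Chain}: a sparse connected set is quasiconvex, with a constant which is logarithmic in its density. This constant does not depend on the way the set was built, so that no loss accumulates along the merging process.

\medbreak

Section~\ref{Applications} contains two applications. Gromov's conjecture (Theorem~\ref{Freeness}) is the case of an empty thin part. Our main result is Theorem~\ref{Main}, which gives the polynomial lower bound for {\em all} congruence subgroups of a cocompact lattice. For this we organize the thin part by means of the subalgebras of small covolume in the order spanned by the subgroup, in the spirit of the use of sublattices by Kleinbock and Margulis~\cite{KM}. The congruence hypothesis enters through a theorem of Finis and Lapid~\cite{FL}.

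\section{Notations and background}\label{Background}

\subsection{Hyperbolic spaces}

Let $X$ be a geodesic metric space. We write $[y,z]$ for a geodesic segment, $B(x,R)$ for a closed ball, and
$$
(y|z)_x=\tfrac12\left(d(x,y)+d(x,z)-d(y,z)\right).
$$
A subset is {\em convex} if it contains every geodesic between two of its points. For $\delta>0$, the space is {\em $\delta$-hyperbolic} if $d(y',z')\leq\delta$ whenever $y'\in[x,y]$, $z'\in[x,z]$ and $d(x,y')=d(x,z')\leq(y|z)_x$. After rescaling we take $\delta=1$. A simply connected complete manifold of curvature at most $-1$ is $1$-hyperbolic. The following facts are standard~\cite[III.H.1 and III.$\Gamma$.3.3]{BH}.
\begin{itemize}
\item Each side of a triangle lies within distance $1$ of the union of the other two. Each side of a quadrilateral lies within distance $2$ of the union of the other three.
\item One has $(y|z)_x\geq d(x,[y,z])-1$, and for any points $z_0,\dots,z_q$,
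\begin{equation}\label{Products}
(z_0|z_q)_x\geq\min_j\,(z_j|z_{j+1})_x-\lceil\log_2q\rceil.
\end{equation}
\item A group of isometries having a bounded orbit has an orbit of diameter at most $6$.
\end{itemize}

\begin{defi}\label{Thin}
Let $\Gamma$ act on $X$ by isometries and let $r>0$. An {\bfseries $r$-thin family} is a $\Gamma$-invariant, possibly empty, family $\YY$ of non-empty convex subsets of $X$ such that:
\begin{enumerate}
\item distinct members of $\YY$ are at distance at least $r$;
\item $d(x,\gamma x)>r$ for every $\gamma\neq1$ and every $x$ lying in no member of $\YY$.
\end{enumerate}
\end{defi}

\subsection{Arithmetic lattices and congruence subgroups}\label{Arith}

Let $\GG\subset\SL_m$ be a connected, simply connected, almost $\QQ$-simple group over $\QQ$. We assume that $\GG(\RR)$ has real rank one and that $\Gamma_0=\GG(\QQ)\cap\SL_m(\ZZ)$ is cocompact in $\GG(\RR)$. Compact factors are allowed, so that every cocompact arithmetic lattice of real rank one arises in this way up to commensurability. The symmetric space of $\GG(\RR)$ is normalized to have curvature at most $-1$.

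Put $K_p=\GG(\QQ_p)\cap\SL_m(\ZZ_p)$ and let $K_p(p^e)$ be the kernel of reduction modulo $p^e$. An open subgroup of $K_p$ has {\em level} $p^e$ if $e\geq0$ is the least integer such that it contains $K_p(p^e)$. Finite index subgroups of $\Gamma_0$ are Zariski dense in $\GG$, and $\Gamma_0$ is dense in $\prod_pK_p$ by strong approximation~\cite[Theorems 4.10 and 7.12]{PR}. For $\Gamma$ of finite index in $\Gamma_0$, the {\em congruence closure} $\Gamma^c$ is the intersection of $\Gamma_0$ with the closure of $\Gamma$ in $\prod_pK_p$. The congruence subgroups are those for which $\Gamma=\Gamma^c$.

\begin{theo}[Finis and Lapid~\cite{FL}]\label{FinisLapid}
There exist an integer $J\geq1$ and $\varepsilon>0$, independent of the prime $p$, with the following property. Every open subgroup of $K_p$ of level $p^e>1$ has a subgroup of index at most $J$ contained in
$$
\left(\HH(\QQ_p)\cap K_p\right)K_p\big(p^{\lceil\varepsilon e\rceil}\big)
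$$
for some proper connected algebraic subgroup $\HH$ of $\GG$ defined over $\QQ_p$.
\end{theo}

We also use a consequence of a theorem of Larsen and Pink~\cite[Theorem 0.2]{LP}: for $\ell$ prime, a non-abelian composition factor of a subgroup of $\GL_m(\FF_\ell)$ either is of Lie type in characteristic $\ell$, or has order bounded in terms of $m$.

\section{Quasiconvexity and splitting criteria}\label{Criteria}

In this section $X$ is $1$-hyperbolic. We first show that sparse sets are quasiconvex. We then use this to recognize when a carrier graph is a tree.

\subsection{A counting criterion for quasiconvexity}

\begin{defi}
A subset $W$ of $X$ is {\bfseries $(n,r)$-sparse} if it is the union of a family of convex sets at mutual distance at least $r$ and of a set $Q$ such that, for every $x\in X$, the set $Q\cap B(x,r/3)$ is covered by $n$ sets of diameter at most $1$.
\end{defi}

A {\em chain} is a finite sequence of points in which consecutive terms are at distance at most $1$.

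\begin{lem}[Quasiconvexity criterion]\label{Chain}
Let $W$ be $(n,r)$-sparse, and suppose that
$$
t\geq4+\log_2(2n+3)\qquad\text{and}\qquad r\geq9t+18.
$$
If $y_0,\dots,y_q$ is a chain in $W$, then $d(x,W)\leq t$ for every point $x$ of every geodesic $[y_0,y_q]$.
\end{lem}

\begin{pf}
We argue by induction on $q$, the case $q=0$ being trivial. Suppose that $x\in[y_0,y_q]$ satisfies $d(x,W)>t$. For $j<q$, the geodesics $[y_0,y_j]$ lie within distance $t$ of $W$. The triangle $y_0y_{q-1}y_q$ then shows that $[y_0,y_q]$ lies within distance $t+1$ of $W$. The triangles $xy_0y_j$ show in turn that all the $[x,y_j]$ lie within distance $t+2$ of $W$.

We use this to pull the chain back into a ball around $x$. If $d(x,y_j)\leq2t+3$, put $z_j=y_j$. Otherwise, choose $z_j\in W$ at distance at most $t+3$ from the point of $[x,y_j]$ at distance $2t+3$ from $x$. In both cases,
$$
z_j\in W\cap B(x,3t+6)\subset B(x,r/3)\qquad\text{and}\qquad(y_j|z_j)_x\geq t.
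$$
Since $(y_j|y_{j+1})_x\geq d(x,y_j)-1\geq t-1$, inequality~\eqref{Products} gives $(z_j|z_{j+1})_x\geq t-3$.

The ball $B(x,r/3)$ meets at most one of the convex sets composing $W$. So the $z_j$ can be distributed into at most $n+1$ classes, each of which either has diameter at most $1$ or lies in a convex subset of $W$. Two points $z,z'$ of the same class satisfy $(z|z')_x\geq t-1$. This is clear in the first case, and in the second one it follows from $d(x,[z,z'])>t$.

Starting from $z_0$, jump to the last term of the same class, move to the next term, and repeat until $z_q$ is reached. This uses at most two terms of each class. Adding $y_0$ and $y_q$ at the ends, we obtain a sequence with at most $2n+3$ steps in which all consecutive products are at least $t-3$. By~\eqref{Products},
$$
0=(y_0|y_q)_x\geq t-3-\lceil\log_2(2n+3)\rceil>0,
$$
a contradiction.
\end{pf}

\subsection{A splitting criterion}

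Until the end of this section, $\Gamma$ is a non-trivial group generated by $k$ elements, acting on $X$ by isometries with an $r$-thin family $\YY$. We assume that
\begin{equation}\label{Hyp}
r\geq30\log_2k+200,\qquad d(x,\gamma x)>5\quad\text{for all $x\in X$ and $\gamma\neq1$.}
\end{equation}
Put
$$
t=\lceil3\log_2k\rceil+16,\qquad L=2t+20,\qquad n=12k^2L.
$$
We have $L\leq6\log_2k+54\leq64k$, hence $2n+3\leq2^{11}k^3$. Therefore
\begin{equation}\label{Constants}
t\geq4+\log_2(2n+3)\qquad\text{and}\qquad r\geq10t+30,
\end{equation}
and Lemma~\ref{Chain} applies with these values.

Let $\Sigma$ be a finite set of geodesic segments of length at most $L$. A {\em $\Sigma$-set} is a path connected subset of $X$ which is the union of a non-empty collection of $\Gamma$-translates of segments of $\Sigma$ and of all the members of $\YY$ meeting these translates.

\begin{lem}\label{SigmaSparse}
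Suppose that $\sharp\Sigma\leq6k^2$, and let $Z$ be a $\Sigma$-set or the empty set. The union of $Z$ and of at most $6k$ segments of length at most $L$ is $(n,r)$-sparse, the convex sets being the members of $\YY$ contained in $Z$.
\end{lem}

\begin{pf}
Cut every segment into $L$ pieces of length at most $1$. The additional segments give at most $6kL$ pieces. A point of $Z$ outside the listed convex sets lies in no member of $\YY$, and belongs to a translate of a piece of a segment of $\Sigma$. Let $y,y'$ belong to the same piece, and suppose that $\gamma y$ and $\gamma'y'$ are two such points in a ball of radius $r/3$. Then $d(\gamma y,\gamma'y)\leq2r/3+1\leq r$, so $\gamma=\gamma'$ by Definition~\ref{Thin}. Hence $6k^2L+6kL\leq n$ pieces suffice.
\end{pf}

\begin{defi}
A {\bfseries carrier} is a connected graph $\Gr$, with loops and multiple edges allowed, on which $\Gamma$ acts with finite quotient and freely on unoriented edges, together with the following $\Gamma$-equivariant data.
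\begin{enumerate}
\item Each vertex $v$ is either {\bfseries free} or {\bfseries marked}, and is given a subset $Z_v$ of $X$. If $v$ is free, its stabilizer is trivial and $Z_v$ is a point. If $v$ is marked, $Z_v$ is a $\Sigma$-set.
\item Each edge from $v$ to $w$ is given a geodesic segment from a point of $Z_v$ to a point of $Z_w$.
\end{enumerate}
The {\bfseries length} of $\Gr$ is the sum of the lengths of these segments over the orbits of edges. We denote by $\beta$ the first Betti number of $\Gamma\backslash\Gr$ and by $s$ its number of marked vertices.
\end{defi}

Fix $\beta$, the marked vertices and their sets $Z_v$. Among the carriers with these data, choose one whose length is less than the infimum plus $1$. Without increasing the length or changing $\beta$, we may delete the free vertices of degree $1$, and suppress those of degree $2$ unless the quotient is a single loop. We call the result a {\em tight} carrier. If its quotient has $E$ edges and $f$ free vertices, then $E=\beta-1+f+s$, and $3f\leq2E$ except for the single loop. In all cases,
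\begin{equation}\label{Edges}
\beta+s\leq k\quad\Longrightarrow\quad E\leq3k.
\end{equation}

Tightness is used through the following move. Let $e$ be an oriented edge with segment $[x,y]$, and let $u$ be an interior point of this segment. Subdivide the orbit of $e$ at $u$. Consider a path in $\Gr$ which starts at the terminal vertex of $e$ and avoids the orbit of the open edge $(u,y)$. If it ends at a vertex $w$, let $z$ be any point of $Z_w$. If it ends inside an edge, let $z$ be the corresponding point of $X$, and subdivide there. Delete the orbit of $(u,y)$ and insert an orbit of edges with segment $[u,z]$. The graph is still connected and $\beta$ is unchanged. In a tight carrier we thus have
\begin{equation}\label{Slide}
d(u,y)<d(u,z)+1.
\end{equation}

An edge is {\em short} if its segment has length at most $L$, and {\em long} otherwise. The {\em short subgraph} consists of all the vertices and of the short edges.

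\begin{prop}[Tree criterion]\label{Tree}
Let $\Gr$ be a tight carrier with $\beta+s\leq k$ and $\sharp\Sigma\leq6k^2$. Suppose that the short subgraph of $\Gamma\backslash\Gr$ is a forest, each component of which contains at most one marked vertex. Then $\Gr$ is a tree.
\end{prop}

\begin{pf}
The quotient map is injective on the oriented edges issuing from a free vertex. So a reduced path of short edges whose interior vertices are free projects to a reduced path in the forest. If it is non-trivial, its ends have distinct images and are not both marked, and it has at most $3k$ edges by~\eqref{Edges}. Consequently $\Gr$ has no cycle of short edges, and a reduced path of short edges has at most one marked vertex and at most $6k$ edges.

Suppose that $\Gr$ contains an embedded cycle. Let $e_1,\dots,e_q$ be its long edges, oriented and ordered along the cycle, with indices modulo $q\geq1$. Let $[x_i,y_i]$ be the segment of $e_i$ and $c_i$ its midpoint. Fix $o\in X$ and choose $i$ for which $R=d(o,c_i)$ is maximal. Reversing the cycle if necessary, we may assume that $d(y_i,c_i)\leq(o|x_i)_{y_i}$. Let $u\in[c_i,y_i]$ be at distance $6$ from $c_i$. Then
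\begin{equation}\label{Far}
d(u,y_i)>L/2-6=t+4.
\end{equation}
The points $c_i$ and $u$ are within distance $1$ of the corresponding points of $[y_i,o]$, so $d(o,u)\geq R+4$. On the other hand $[c_i,c_{i+1}]\subset B(o,R+1)$. In the quadrilateral $c_iy_ix_{i+1}c_{i+1}$, the point $u$ is therefore within distance $2$ of $[y_i,x_{i+1}]$ or of $[x_{i+1},c_{i+1}]$.

Suppose first that it is within distance $2$ of $[y_i,x_{i+1}]$. Let $W$ be the union of the segments and of the sets $Z_v$ along the path of short edges joining $e_i$ to $e_{i+1}$. This set is path connected, contains $y_i$ and $x_{i+1}$, and is $(n,r)$-sparse by Lemma~\ref{SigmaSparse}. By Lemma~\ref{Chain}, there exists $z\in W$ with $d(u,z)\leq t+3$. Then~\eqref{Slide} contradicts~\eqref{Far}.

So there exists $z\in[x_{i+1},c_{i+1}]$ with $d(u,z)\leq2$. Follow the cycle from the terminal vertex of $e_i$ to $z$. This path uses only short edges and the first half of $e_{i+1}$. It avoids the orbit of $(u,y_i)$, which gives the same contradiction, unless $e_{i+1}$ is the image of the reverse of $e_i$ by some $\gamma\in\Gamma$.

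In this last case $\gamma\neq1$, since the cycle is embedded. Let $T$ be the component of the short subgraph containing the terminal vertex of $e_i$, and let $|T|\subset X$ be the union of its segments and of its sets $Z_v$. As $T$ also contains the initial vertex of $e_{i+1}$, it is invariant under $\gamma$. By~\eqref{Slide}, every $w\in[c_i,y_i]$ satisfies
$$
d(w,|T|)\leq d(w,y_i)\leq d(w,|T|)+1.
$$
Write $z=\gamma u'$ with $u'\in[c_i,y_i]$. The numbers $d(u,|T|)$ and $d(u',|T|)=d(z,|T|)$ differ by at most $2$. Hence $d(u,u')\leq3$ and $d(u,\gamma u)\leq5$, which contradicts~\eqref{Hyp}.
\end{pf}

\begin{theo}[Splitting criterion]\label{Splitting}
Under the assumptions~\eqref{Hyp}, there exists a carrier which is a tree, with $\sharp\Sigma\leq6k^2$. In particular, if $\Gamma$ is one-ended, then it preserves a $\Sigma$-set with $\sharp\Sigma\leq6k^2$.
\end{theo}

\begin{pf}
Start with $\Sigma=\emptyset$ and with the Cayley graph of the $k$ generators, mapped to an orbit in $X$. This is a carrier with $(\beta,s)=(k,0)$. Replace it by a tight one. If the forest condition of Proposition~\ref{Tree} fails, then the short subgraph of the quotient contains a subgraph $\tau$ of one of the following types:
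\begin{enumerate}
\item an arc joining two distinct marked vertices, with free interior vertices;
\item a circle containing exactly one marked vertex;
\item a circle containing no marked vertex.
\end{enumerate}
Add to $\Sigma$ the segment of one lift of each edge of $\tau$. Collapse each component of the preimage of $\tau$ to a marked vertex. Give this vertex the union of the sets $Z_v$ of the component, of its segments, and of the members of $\YY$ meeting these segments. This is a $\Sigma$-set, so we obtain a new carrier. According to the type of $\tau$, the pair $(\beta,s)$ becomes
$$
(\beta,s-1),\qquad(\beta-1,s)\qquad\text{or}\qquad(\beta-1,s+1).
$$
Make the carrier tight again and repeat. The sum $\beta+s$ never increases, while $2\beta+s$ decreases at each step. There are thus at most $2k$ steps, each adding at most $3k$ segments by~\eqref{Edges}. When the process stops, the carrier is a tree by Proposition~\ref{Tree}.

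A finitely generated one-ended group acting on a tree, freely on the edges, fixes a vertex $v$. This vertex is marked, and $Z_v$ is the required set.
\end{pf}

\section{Applications}\label{Applications}

\subsection{Freeness of groups with large displacements}

\begin{theo}\label{Freeness}
Let $\Gamma$ be a group generated by $k\geq1$ elements, acting by isometries on a $\delta$-hyperbolic space $X$. If
$$
d(x,\gamma x)>(30\log_2k+200)\,\delta\qquad\text{for all $x\in X$ and $\gamma\neq1$,}
$$
then $\Gamma$ is free.
\end{theo}

\begin{rk}
The order $\log k$ is optimal. Indeed, principal congruence covers of a closed arithmetic hyperbolic surface have genus $g\to\infty$ and systole at least a constant times $\log g$ (Buser and Sarnak~\cite{BS}).
\end{rk}

\begin{pf}
Take $\delta=1$, $r=30\log_2k+200$ and $\YY=\emptyset$. No non-trivial subgroup of $\Gamma$ has a bounded orbit, so $\Gamma$ is torsion-free. Suppose that it is not free. By the theorems of Grushko and Stallings~\cite{Sta}, it has a one-ended free factor generated by at most $k$ elements. We may thus assume that $\Gamma$ is one-ended. Let $Z$ be the invariant set given by Theorem~\ref{Splitting}. Since $\YY$ is empty, every subset of $Z$ is $(n,r)$-sparse. By Lemma~\ref{Chain}, a geodesic joining the ends of a chain in $Z$ lies within distance $t$ of {\em this chain}.

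Fix $x_0\in Z$ and join it to its image under each generator by a chain in $Z$. Let $P$ be the finite set of points of these chains. A path from $g$ to $h$ in the Cayley graph gives a chain from $gx_0$ to $hx_0$, contained in the sets $\gamma P$ for $\gamma$ on the path. Since $4t\leq r$, only finitely many $\gamma P$ come within distance $2t$ of $P$. As $\Gamma$ is one-ended, there is a finite set $F\subset\Gamma$ such that any $g,h\notin F$ are joined by a path avoiding these elements $\gamma$. It follows that
\begin{equation}\label{Avoid}
d(P,[gx_0,hx_0])>t\qquad\text{for all $g,h\notin F$.}
\end{equation}
Now choose $g$ with $d(x_0,gx_0)$ very large. The midpoint of $[x_0,gx_0]$ is within distance $t$ of some $\gamma P$. Then $\gamma^{-1}x_0$ and $\gamma^{-1}gx_0$ are far from $P$, so that $\gamma^{-1}$ and $\gamma^{-1}g$ lie outside $F$. This contradicts~\eqref{Avoid}.
\end{pf}

\subsection{Polynomial growth of the rank of congruence subgroups}

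We return to the notations of Section~\ref{Arith}, and $X$ is now the symmetric space of $\GG(\RR)$.

\begin{theo}\label{Main}
There exist $c,\alpha>0$, depending only on $\GG\subset\SL_m$, such that every finite index subgroup $\Gamma$ of $\Gamma_0$ satisfies
$$
\rank(\Gamma)\geq c\,[\Gamma_0:\Gamma^c]^\alpha.
$$
In particular, a congruence subgroup of index $v$ needs at least $cv^\alpha$ generators.
\end{theo}

The two sides are compared through the index of an order. With $J$ as in Theorem~\ref{FinisLapid}, let $\rho$ be the representation of $\GG$ given by the lattice
$$
V=\bigoplus_{j=0}^{Jm}(\ZZ^m)^{\otimes j}.
$$
Let $A$ be the $\QQ$-algebra spanned by $\rho(\GG(\QQ))$, let $a$ be its dimension, and put $A_\ZZ=A\cap\End(V)$. Every polynomial function of degree at most $Jm$ on $\GG$ is the composite of $\rho$ and of a linear form. The $\ZZ$-span $\Lambda$ of $\rho(\Gamma)$ is a subring of $A_\ZZ$. By Zariski density, its index
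$$
I(\Gamma)=[A_\ZZ:\Lambda]
$$
is finite.

\begin{pf}
By cocompactness, the non-trivial elements of $\Gamma_0$ which move some point of $X$ by at most $5$ form finitely many conjugacy classes. Fix a normal subgroup $\Gamma_1$ of finite index avoiding them. The group $\Gamma'=\Gamma\cap\Gamma_1$ satisfies $\rank(\Gamma')\leq[\Gamma_0:\Gamma_1]\rank(\Gamma)$ and $I(\Gamma')\geq I(\Gamma)$. If $I(\Gamma')$ is large enough, Propositions~\ref{Volume} and~\ref{Family} below give
$$
\eta\log I(\Gamma')<30\log_2\rank(\Gamma')+200
$$
with a constant $\eta>0$. So $\rank(\Gamma)$ is at least a constant times a positive power of $I(\Gamma)$, this being trivial when $I(\Gamma')$ is bounded. Proposition~\ref{Index} concludes the proof.
\end{pf}

\subsubsection{Lower bound for the rank from a thin family}

\begin{prop}\label{Volume}
Let $\Gamma$ have finite index in $\Gamma_1$. Suppose that it admits an $r$-thin family which is empty or has at least two members. Then $r<30\log_2\rank(\Gamma)+200$.
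\end{prop}

\begin{pf}
Otherwise~\eqref{Hyp} holds with $k=\rank(\Gamma)$. The group $\Gamma$ is one-ended because $\dim X\geq2$. Let $Z$ be the invariant set given by Theorem~\ref{Splitting}. Any point of $X$ is the midpoint of arbitrarily long geodesics, whose ends are at bounded distance from $Z$ by cocompactness. It is therefore within distance $2$ of a geodesic with ends in $Z$. By Lemmas~\ref{Chain} and~\ref{SigmaSparse}, it is within distance $t+2$ of $Z$.

By assumption, there is a point $x$ at distance at least $r/2$ from all the members of the family. Then $Z\cap B(x,r/3)$ is covered by $n$ sets of diameter at most $1$. Hence $B(x,r/3-t-3)$ is covered by $n$ balls of radius $t+4$. Since the curvature is at most $-1$, increasing the radius of a ball by $u$ multiplies its volume by at least $e^u$. Using~\eqref{Constants}, we get
$$
2^t>n\geq e^{r/3-2t-7}\geq e^t,
$$
which is absurd.
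\end{pf}

\subsubsection{Construction of the thin family}

\begin{prop}\label{Family}
There exists $\eta>0$ such that, if $\Gamma$ has finite index in $\Gamma_1$ and $I(\Gamma)$ is large enough, then $\Gamma$ admits an $r$-thin family with $r=\eta\log I(\Gamma)$, which is empty or has at least two members.
\end{prop}

The proof occupies the rest of this subsection. All the constants are independent of $\Gamma$.

\medbreak

{\bfseries\noindent Norms and covolumes.~---}
Fix $x_0\in X$. By Mostow~\cite{Mos}, there is a scalar product on $V\otimes\RR$, invariant under the stabilizer of $x_0$, for which the infinitesimal transvections at $x_0$ act by symmetric operators. For $x=gx_0$ and $u\in A\otimes\RR$, let $\|u\|_x$ be the Hilbert--Schmidt norm of $\rho(g)^{-1}u\rho(g)$. These norms are submultiplicative. There is a constant $\kappa\geq1$ such that
\begin{equation}\label{Norms}
\|u\|_y\leq e^{\kappa d(x,y)}\|u\|_x,\qquad
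\|\rho(\gamma)\|_x\leq e^{\kappa(1+d(x,\gamma x))},\qquad
\|u\|_x\geq e^{-\kappa}\ \text{ if $0\neq u\in A_\ZZ$.}
\end{equation}
The first two inequalities come from the Cartan decomposition. The last one holds because $\Gamma_0$ normalizes $A_\ZZ$ and is cocompact.

For a unital $\QQ$-subalgebra $B$ of $A$, let $h_B(x)$ be the logarithm of the covolume of $\Lambda\cap B$ in $B\otimes\RR$ for the norm $\|\cdot\|_x$. Along a geodesic, the squared covolume is the squared norm of the orbit of a vector, in an exterior power, under a one-parameter group of symmetric operators. It is a sum of exponentials with non-negative coefficients, so that {\em $h_B$ is convex}. Conjugation by $\GG$ has determinant $1$ on $A$. After increasing $\kappa$, we thus have
\begin{equation}\label{Full}
h_A(x)\geq\log I(\Gamma)-\kappa\qquad\text{for all $x\in X$.}
\end{equation}

\begin{lem}\label{Minkowski}
There exists $C\geq1$ such that, for all $x\in X$ and $T\geq1$:
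\begin{enumerate}
\item if $B$ is generated as an algebra by elements $u\in\Lambda$ with $\log\|u\|_x\leq T$, then $h_B(x)\leq CT$;
\item if $h_B(x)\leq T$, then $B$ is spanned by elements $u\in\Lambda$ with $\log\|u\|_x\leq CT$.
\end{enumerate}
\end{lem}

\begin{pf}
In the first case, $B$ has a basis made of products of at most $a$ generators. These products lie in $\Lambda$, and Hadamard's inequality applies. In the second case, Minkowski's second theorem bounds the product of the successive minima of $\Lambda\cap B$ by a constant times $e^T$. Each of them is at least $e^{-\kappa}$ by~\eqref{Norms}, so the largest one is also at most a constant times $e^T$.
\end{pf}

{\bfseries\noindent Small subalgebras.~---}
Put
$$
C_1=C(C+3\kappa),\qquad\eta=\tfrac12C_1^{-a},\qquad r=\eta\log I(\Gamma),\qquad T_j=C_1^jr.
$$
We assume $I(\Gamma)$ so large that $r\geq4$ and $\log I(\Gamma)>2\kappa$. For a subalgebra $B$, the set $\Delta_B=\{\gamma\in\Gamma\mid\rho(\gamma)\in B\}$ is a subgroup of $\Gamma$. We say that $B$ is {\em small} if $\Delta_B\neq\{1\}$ and $h_B(x)\leq T_{\dim B}$ for some $x\in X$. This notion is invariant under conjugation by $\Gamma$. By~\eqref{Full}, the algebra $A$ is not small.

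Every non-trivial element of $\Gamma$ has a unique axis in $X$. For $B$ small, let $X_B$ be the closed convex hull of the axes of the non-trivial elements of $\Delta_B$. The set $\{h_B\leq T_{\dim B}\}$ is non-empty, closed and convex. It is invariant under $\Delta_B$, which normalizes $\Lambda\cap B$. Such a set contains all these axes, because the projection onto it is equivariant and does not increase distances. Therefore
\begin{equation}\label{OnHull}
h_B\leq T_{\dim B}\quad\text{on $X_B$.}
\end{equation}
Let $\YY$ be the family of the closed $r$-neighbourhoods of the sets $X_B$, where $B$ runs over the small subalgebras which are maximal for inclusion. It is a $\Gamma$-invariant family of convex sets.

\medbreak

{\bfseries\noindent Proof of Proposition~\ref{Family}.~---}
Let $B\neq B'$ be maximal small subalgebras, and suppose that $x\in X_B$ and $x'\in X_{B'}$ are at distance at most $3r$. The algebra $B''$ which they generate has dimension $j$ greater than both $\dim B$ and $\dim B'$. By~\eqref{OnHull}, Lemma~\ref{Minkowski} and~\eqref{Norms}, it is generated by elements $u\in\Lambda$ with $\log\|u\|_x\leq CT_{j-1}+3\kappa r$. Hence
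$$
h_{B''}(x)\leq C(CT_{j-1}+3\kappa r)\leq T_j.
$$
So $B''$ is small, which contradicts maximality. The corresponding members of $\YY$ are thus at distance at least $r$.

Next, suppose that $d(x,\gamma x)\leq r$ with $\gamma\neq1$. By~\eqref{Norms} and Lemma~\ref{Minkowski}, we have $h_{\QQ[\rho(\gamma)]}(x)\leq2C\kappa r\leq T_1$. So $\QQ[\rho(\gamma)]$ is small. It lies in a maximal small subalgebra $B$, and $X_B$ contains the axis of $\gamma$. Let $y$ be the projection of $x$ onto this axis. As $d(y,\gamma y)>5$, the midpoint of $[y,\gamma y]$ is at distance more than $2$ from $[x,y]$ and from $[\gamma x,\gamma y]$. It is then within distance $2$ of $[x,\gamma x]$, which gives $r\geq2d(x,y)-4$. Hence $d(x,X_B)\leq r$, and $x$ lies in a member of $\YY$. The family is therefore $r$-thin.

Finally, suppose that there is exactly one maximal small subalgebra $B$. Then $\Delta_B$ is an infinite normal subgroup of $\Gamma$. Its Zariski closure is a normal $\QQ$-subgroup of $\GG$ of positive dimension, hence is $\GG$. This forces $B=A$, which is not small.
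\hfill$\square$

\subsubsection{Lower bound for the index of the order}

\begin{prop}\label{Index}
There exists a constant $C_2$ such that $[\Gamma_0:\Gamma^c]\leq C_2\,I(\Gamma)^{C_2}$ for every finite index subgroup $\Gamma$ of $\Gamma_0$.
\end{prop}

Let $H$ be the closure of $\Gamma$ in $\prod_pK_p$, which is an open subgroup. Let $H_p$ be its projection to $K_p$, let $p^{e_p}$ be the level of $H_p$, and put $N=\prod_pp^{e_p}$. The Proposition follows from the next two lemmas.

\begin{lem}
One has $I(\Gamma)\geq N^\varepsilon$, with $\varepsilon$ as in Theorem~\ref{FinisLapid}.
\end{lem}

\begin{pf}
Let $p$ divide $N$ and put $e=\lceil\varepsilon e_p\rceil$. By Theorem~\ref{FinisLapid}, there are a proper connected $\QQ_p$-subgroup $\HH$ and elements $g_1,\dots,g_J\in K_p$ such that
$$
H_p\subset\bigcup_{i=1}^Jg_i\left(\HH(\QQ_p)\cap K_p\right)K_p(p^e).
$$
There is a non-zero polynomial function $f_0$ on $\GG$, of degree at most $m$ and with coefficients in $\QQ_p$, which vanishes on $\HH$. Indeed, if the Lie algebra $\mathfrak h$ of $\HH$ is not an ideal, take $f_0(g)=\psi(\Ad(g)\xi)$ for a suitable $\xi\in\mathfrak h$ and a suitable linear form $\psi$ vanishing on $\mathfrak h$. If it is an ideal, take $f_0(g)=\psi(\Ad(g)\xi-\xi)$ with $\xi\neq0$ in the complementary ideal and a suitable $\psi$.

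Since $\GG$ is irreducible, the function $\prod_if_0(g_i^{-1}g)$ is non-zero. It has degree at most $Jm$, so it equals $\varphi(\rho(g))$ for a non-zero linear form $\varphi$ on $A\otimes\QQ_p$. Rescale $\varphi$ so that $\varphi(A_\ZZ\otimes\ZZ_p)=\ZZ_p$. Every $\gamma\in\Gamma$ is congruent modulo $p^e$ to some $g\in K_p$ with $\varphi(\rho(g))=0$. As $A_\ZZ$ is saturated in $\End(V)$, we have $\rho(\gamma)-\rho(g)\in p^eA_\ZZ\otimes\ZZ_p$. Hence $\varphi(\Lambda)\subset p^e\ZZ_p$, and $p^e$ divides $I(\Gamma)$.
\end{pf}

\begin{lem}
There exists a constant $C_3$ such that $[\Gamma_0:\Gamma^c]\leq C_3N^{C_3}$.
\end{lem}

\begin{pf}
Put $H'_p=H\cap K_p$. By Goursat's lemma, it is normal in $H_p$, and $H_p/H'_p$ is a quotient of a closed subgroup of $\prod_{\ell\neq p}\GL_m(\ZZ_\ell)$.

For $\ell\neq p$, a pro-$p$ subgroup of $\GL_m(\ZZ_\ell)$ is a finite $p$-group. It is monomial over an algebraic closure, so its derived length is bounded in terms of $m$. The same bound holds for the pro-$p$ subgroups of $H_p/H'_p$, in particular for the image of $K_p(p^{\max(e_p,1)})$. Now the Lie algebra of $\GG$ is perfect, and so is its reduction modulo almost every prime. Thus, for $j\geq1$, the closed commutator subgroup of $K_p(p^j)$ contains $K_p(p^{2j+c_p})$, with $c_p=0$ for almost all $p$. We deduce that
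\begin{equation}\label{Level}
H'_p\supset K_p\big(p^{C_4\max(e_p,1)}\big)
\end{equation}
for an integer $C_4$ independent of $p$ and $\Gamma$.

Suppose now that $e_p=0$ and $H'_p\neq K_p$. For large $p$, the group $K_p$ is perfect and its simple quotients are of Lie type in characteristic $p$. One of them is a quotient of $K_p/H'_p$, hence a composition factor of a subgroup of $\GL_m(\FF_\ell)$ for some $\ell\neq p$. Only finitely many simple groups are of Lie type in two characteristics. By the theorem of Larsen and Pink, $p$ is therefore less than a constant $p_0$.

So $H'_p=K_p$ unless $p<p_0$ or $p$ divides $N$. Together with~\eqref{Level}, this gives
$$
[\Gamma_0:\Gamma^c]\leq\prod_p[K_p:H'_p]\leq\Big(N\prod_{p<p_0}p\Big)^{m^2C_4},
$$
as required.
\end{pf}

\subsubsection{What remains open}

Theorem~\ref{Main} and Schreier's formula place the rank of a congruence subgroup of index $v$ between $cv^\alpha$ and $\rank(\Gamma_0)\,v$. We do not determine the true exponent. Our $\alpha$ is small and depends on $\Gamma_0$, and the method does not decide whether the growth is linear. We also leave aside non-uniform lattices: cocompactness is used in the lower bound on displacements in~\eqref{Hyp}, in the last inequality of~\eqref{Norms}, and in Proposition~\ref{Volume}.

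\begin{thebibliography}{KW04}

\bibitem[Ago13]{Agol} I.~Agol, \emph{The virtual Haken conjecture}, Doc. Math. \textbf{18} (2013).

\bibitem[Arz06]{Arz} G.~Arzhantseva, \emph{A dichotomy for finitely generated subgroups of word hyperbolic groups}, Contemp. Math. \textbf{394} (2006).

\bibitem[AD23]{AD} G.~Avramidi and T.~Delzant, \emph{Group rings and hyperbolic geometry}, arXiv:2309.16791.

\bibitem[BD20]{BD} M.~Belolipetsky and C.~D\'oria, \emph{Free subgroups of $3$-manifold groups}, Groups Geom. Dyn. \textbf{14} (2020).

\bibitem[BH99]{BH} M.~Bridson and A.~Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem[BS94]{BS} P.~Buser and P.~Sarnak, \emph{On the period matrix of a Riemann surface of large genus}, Invent. Math. \textbf{117} (1994).

\bibitem[FL18]{FL} T.~Finis and E.~Lapid, \emph{An approximation principle for congruence subgroups}, J. Eur. Math. Soc. \textbf{20} (2018).

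\bibitem[Gel11]{Gel} T.~Gelander, \emph{Volume versus rank of lattices}, J. Reine Angew. Math. \textbf{661} (2011).

\bibitem[Gro87]{Gro87} M.~Gromov, \emph{Hyperbolic groups}, Essays in group theory, MSRI Publ. \textbf{8}, Springer, 1987.

\bibitem[Gro09]{Gro09} M.~Gromov, \emph{Singularities, expanders and topology of maps. Part 1}, Geom. Funct. Anal. \textbf{19} (2009).

\bibitem[KW03]{KW03} I.~Kapovich and R.~Weidmann, \emph{Nielsen methods and groups acting on hyperbolic spaces}, Geom. Dedicata \textbf{98} (2003).

\bibitem[KW04]{KW04} I.~Kapovich and R.~Weidmann, \emph{Freely indecomposable groups acting on hyperbolic spaces}, Internat. J. Algebra Comput. \textbf{14} (2004).

\bibitem[KM98]{KM} D.~Kleinbock and G.~Margulis, \emph{Flows on homogeneous spaces and Diophantine approximation on manifolds}, Ann. of Math. \textbf{148} (1998).

\bibitem[LP11]{LP} M.~Larsen and R.~Pink, \emph{Finite subgroups of algebraic groups}, J. Amer. Math. Soc. \textbf{24} (2011).

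\bibitem[LS22]{LS} A.~Lubotzky and R.~Slutsky, \emph{On the asymptotic number of generators of high rank arithmetic lattices}, Michigan Math. J. \textbf{72} (2022).

\bibitem[Mos55]{Mos} G.~D.~Mostow, \emph{Self-adjoint groups}, Ann. of Math. \textbf{62} (1955).

\bibitem[PR94]{PR} V.~Platonov and A.~Rapinchuk, \emph{Algebraic groups and number theory}, Academic Press, 1994.

\bibitem[Sou08]{Souto} J.~Souto, \emph{The rank of the fundamental group of certain hyperbolic $3$-manifolds fibering over the circle}, Geom. Topol. Monogr. \textbf{14} (2008).

\bibitem[Sta68]{Sta} J.~Stallings, \emph{On torsion-free groups with infinitely many ends}, Ann. of Math. \textbf{88} (1968).

\bibitem[Whi02]{White} M.~White, \emph{Injectivity radius and fundamental groups of hyperbolic $3$-manifolds}, Comm. Anal. Geom. \textbf{10} (2002).

\bibitem[Xue92]{Xue} X.~Xue, \emph{On the Betti numbers of a hyperbolic manifold}, Geom. Funct. Anal. \textbf{2} (1992).

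\end{thebibliography}

\end{document}
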